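\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate,1]{label=(\roman*)}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}
\theoremstyle{definition}
\newtheorem{Def}[Thm]{Definition}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\newtheorem{Ex}[Thm]{Example}
\newcommand{\cD}{\mathcal D}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\bA}{\mathbb A}
\newcommand{\bN}{\mathbb N}
\newcommand{\Dqc}{\mathbf D^b_{\mathrm{qc}}}
\newcommand{\Dqh}{\mathbf D^b_{\mathrm{qh}}}
\newcommand{\ul}{\underline}
\DeclareMathOperator{\Ch}{Ch}
\DeclareMathOperator{\RHom}{RHom}

\title{Direct images of holonomic logarithmic D-modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The holonomic logarithmic D-modules of Koppensteiner and Talpo are not stable under direct images. We replace coherence by a finiteness condition on the derived restrictions to the log strata. The resulting modules form an abelian category with finite-dimensional Ext groups, which contains both the logarithmic and the ordinary holonomic modules. They are stable under inverse images and tensor products, and under direct image along $f$ if and only if $f$ is exact. For an arbitrary morphism, the direct image acquires this finiteness and stabilizes after log blow-ups and root constructions. The stable direct image satisfies base change for all squares and preserves nilpotence of residues. Neither properness nor regularity is assumed.
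\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Holonomic D-modules owe their role as coefficients for de Rham cohomology to a theorem of Bernstein: they are preserved by direct and inverse images along all morphisms of smooth varieties \cite[Theorem~3.2.3]{HTT}.

Koppensteiner and Talpo \cite{KT} carried holonomicity over to logarithmic geometry, with a logarithmic Riemann--Hilbert correspondence in view. They obtained a Bernstein inequality and a duality, but found that Bernstein's theorem fails. The direct image of a holonomic module along an open immersion may not be coherent. There may be no holonomic extension at all \cite[Remark~5.3]{KT}. An ordinary holonomic module need not be holonomic when viewed as a logarithmic one \cite[Remark~3.23]{KT}.

Positive results were obtained under restrictions on the morphism. Illusie, Kato and Nakayama \cite{IKN} treat connections and morphisms which are proper, log smooth and exact. Koppensteiner \cite{Ko} treats holonomic modules and projective morphisms, under a condition on the log structures.

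\subsection*{Bernstein's theorem in logarithmic geometry}

We prove a form of Bernstein's theorem for all morphisms of smooth varieties with simple normal crossings boundary. There are two separate obstacles, and each can be seen in an example.

For the first, take the line $\bA^1$ with boundary $\{0\}$ and put $s=x\partial_x$. The modules $k[x,x^{-1}]$ and $k[x,x^{-1}]/k[x]$ are not finitely generated over the ring $k\langle x,s\rangle$ of logarithmic operators. Yet their derived fibres at the origin have total dimension $0$ and $1$. The skyscraper $k[s]$ is finitely generated, but its fibre is infinite-dimensional. The fibre is thus a better measure of size than the number of generators.

Accordingly we call a quasi-coherent complex \emph{quasi-holonomic} if its derived restriction to every log stratum is holonomic. Holonomic modules in the sense of \cite{KT} have this property, as do ordinary holonomic modules. Inverse images and tensor products preserve it. Our first main result is that \emph{the direct image along $f$ preserves quasi-holonomicity if and only if $f$ is exact} (Theorem~\ref{thm:exact}). This covers all open immersions, and all morphisms whose target has smooth boundary. From it we deduce that Ext groups are finite-dimensional (Corollary~\ref{cor:ext}) and that quasi-holonomic modules form an abelian category (Theorem~\ref{thm:abelian}).

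The second obstacle appears on the plane with the coordinate axes as boundary. The direct image of $\cO$ along the diagonal $\bA^1\to\bA^2$ has an infinite-dimensional fibre at the origin. Enlarging the category cannot help here. Any class containing $\cO$ that is stable under tensor products and all direct images has objects with infinite-dimensional cohomology (Example~\ref{ex:infinite}). However, once the origin is blown up, the diagonal meets the boundary transversally and the problem disappears.

Our second main result says that this always happens. \emph{For every morphism, the direct image becomes quasi-holonomic after log blow-ups and root constructions on the target, and is then compatible with all further ones} (Theorem~\ref{thm:stable}). In the limit over these modifications we get direct images along arbitrary morphisms. They are compatible with composition, and they satisfy the projection formula and base change with no transversality assumption. They also preserve nilpotence of residues (Theorem~\ref{thm:formalism}). This last statement extends the monodromy theorem of \cite{IKN} to morphisms which need not be proper, log smooth or exact, and to coefficients with arbitrary singularities.

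We do not obtain all six operations. The quasi-holonomic category is the smallest one with the above stability properties (Corollary~\ref{cor:minimal}), and it provably has no duality compatible with restriction to open subsets (Remark~\ref{rem:noduality}). Nor do we address the Riemann--Hilbert correspondence itself.

Several ideas are borrowed. The definition is modelled on Hartshorne's cofinite modules \cite{Ha} and on Bernstein's fibrewise criterion for holonomicity. Modifying the base to gain finiteness goes back to Sabbah \cite{Sa}, and Kummer covers play a similar role in \cite{IKN}. The combinatorial input is that of Abramovich and Karu \cite{AK}, in a stacky form as in \cite{Mo}. For sheaves of $\cO$-modules, limits over root stacks and log blow-ups are studied in \cite{TV,SST}.

\subsection*{Outline of the paper}

Section~\ref{sec:prelim} recalls modifications and the operations on logarithmic D-modules. Section~\ref{sec:qh} introduces quasi-holonomic complexes and finds generators for them. Exact morphisms are treated in Section~\ref{sec:exact}, the abelian category in Section~\ref{sec:abelian}, and arbitrary morphisms in Section~\ref{sec:all}.

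\subsection*{Notations and assumptions}

The base field $k$ is algebraically closed of characteristic $0$. Schemes and stacks are separated and of finite type over $k$, and smooth ones are equidimensional. The symbols $\cT_X$, $\Omega_X$, $\omega_X$, $T^*X$ and $\cD_X$ denote the logarithmic objects, and $\ul X$ is $X$ with empty boundary. Inverse images and tensor products are derived. Modules are left modules unless we say otherwise, and we change sides with $\omega_X$. We use the classical theory of holonomic modules \cite[Chapter~3]{HTT} freely.

\section{Preliminaries}\label{sec:prelim}

\subsection{Log varieties and their modifications}

A \emph{log variety} is a smooth scheme $X$ with a simple normal crossings divisor $\partial X=\bigcup D_i$. A \emph{log orbifold} is a smooth Deligne--Mumford stack with such a divisor, covered by open substacks $[V/G]$ with $V$ affine and $G$ finite. The \emph{strata} are the connected components of the sets $\bigcap_{i\in I}D_i\setminus\bigcup_{i\notin I}D_i$. \emph{Coordinates} on a log variety are given by an \'etale map $(x,z)\colon X\to\bA^r\times\bA^{n-r}$ with $\partial X=\{x_1\cdots x_r=0\}$.

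A morphism $f\colon X\to Y$ is required to satisfy $f^{-1}(\partial Y)\subseteq\partial X$. If $E_j$ are the components of $\partial Y$, then $f^*E_j=\sum_i a_{ij}D_i$ with $a_{ij}\in\bN$. Each stratum of $X$ maps into a stratum of $Y$.

\begin{Def}
The morphism $f$ is \emph{exact} if for every $i$ at most one $a_{ij}$ is non-zero. It is \emph{saturated} if moreover $a_{ij}\le1$ for all $i,j$.
\end{Def}

Both conditions are \'etale local, and strict morphisms are saturated. If $f$ is a saturated morphism of log varieties, then near any point and its image there are coordinates $(x,z)$ and $(y,w)$ with
\begin{equation}\label{eq:sat}
f^*y_j=\prod_{i\in I_j}x_i \qquad(1\le j\le b),
\end{equation}
where the sets $I_j$ are disjoint and non-empty. Indeed, any unit can be absorbed into one of the $x_i$.

A log variety $X$ has a cone complex $\Sigma_X$, with one ray for each $D_i$ and one cone for each stratum \cite{KKMS}. A \emph{stacky subdivision} is a rational simplicial subdivision of $\Sigma_X$ together with a non-zero lattice point on each ray, called its generator. It determines a log orbifold $X'$ and a morphism $X'\to X$, locally pulled back from a toric Deligne--Mumford stack over $\bA^r$ \cite{BCS,Mo}. We call $X'$ a \emph{modification} of $X$.

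The modifications of $X$ form a cofiltered ordered set. A morphism $\pi$ between two of them is proper and log \'etale, is \'etale locally pulled back from a toric stack in the same way, and satisfies $R\pi_*\cO=\cO$. A morphism $f\colon X\to Y$ induces a map $\Sigma_X\to\Sigma_Y$. It lifts to $X'\to Y'$ precisely when the monoid spanned by the generators of each cone of $X'$ maps into such a monoid of $Y'$. Given $Y'$, this holds for all sufficiently fine $X'$.

\begin{Lem}[cf.~{\cite[Section~4]{AK}}]\label{lem:AK}
Let $f\colon X\to Y$ be a morphism of log varieties and $X_1$ a modification of $X$. There are modifications $X_0$ of $X$ and $Y_0$ of $Y$ such that $X_0$ dominates $X_1$ and $f$ lifts to a saturated morphism $X_0\to Y_0$.
\end{Lem}

\begin{proof}
Subdivide $\Sigma_Y$ simplicially so that $f(\sigma)$ is a union of cones for every cone $\sigma$ of $X_1$. For a cone $\tau$ of this subdivision, $f(\sigma)\cap\tau$ is then a convex union of faces of $\tau$, hence a face; here we work in a cone of $\Sigma_Y$ containing $f(\sigma)$. Thus the cones $\sigma\cap f^{-1}(\tau)$ form a subdivision of $\Sigma_X$ in which every cone maps onto a cone. Triangulate it without adding rays. Every ray now maps onto a ray or to zero.

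On each ray of the target choose a generator so divisible that its preimage on every ray above it lies in the lattice of $X_1$. Take these preimages as generators in the source. On the remaining rays take any non-zero point of the lattice of $X_1$. Each generator maps to a generator or to zero, which is the required condition on $(a_{ij})$.
\end{proof}

\begin{Lem}\label{lem:Obc}
Let $f_0\colon X_0\to Y_0$ be a saturated morphism between modifications of log varieties. Let $\pi\colon Y'\to Y_0$ and $\rho\colon X'\to X_0$ be finer modifications such that $f_0$ lifts to $f'\colon X'\to Y'$. Then $\pi^*Rf_{0*}F\cong Rf'_*\rho^*F$ for every quasi-coherent sheaf $F$ on $X_0$.
\end{Lem}

\begin{proof}
Let $X^\natural=X_0\times_{Y_0}Y'$ be the fibre product of the underlying stacks. By Tor-independent base change and the projection formula, it suffices to show that this product is Tor-independent and that $\sigma\colon X'\to X^\natural$ satisfies $R\sigma_*\cO=\cO$. Both statements are \'etale local.

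Choose coordinates as in \eqref{eq:sat}. The monomial map $h\colon\bA^r\to\bA^b$ is flat with reduced fibres, and it is smooth over the torus. So $X_0$ and $Y_0$ are both flat over $\bA^b$. Since $Y'$ is pulled back from $\bA^b$, Tor-independence follows.

The toric stack defining $Y'$ has \'etale charts given by dominant monomial maps $\bA^b\to\bA^b$. Hence $X^\natural$ is locally smooth over the corresponding base change $Q$ of $h$. The scheme $Q$ is a complete intersection. The map $Q\to\bA^b$ is smooth over the torus and at the generic points of all fibres, so $Q$ is regular in codimension one. Therefore $Q$ is a normal toric variety, and $X^\natural$ has rational singularities. The morphism $\sigma$ is proper and birational. Its relative coarse space has quotient singularities, so $R\sigma_*\cO=\cO$.
\end{proof}

\subsection{Operations on logarithmic D-modules}

Let $\Dqc(X)$ be the bounded derived category of $\cD_X$-modules with quasi-coherent cohomology. On an orbifold we use the \'etale site. For $f\colon X\to Y$ we have the naive inverse image $f^*$ and the direct image $f_\bullet$ of \cite[Definitions~3.12 and~3.14]{KT}. On right modules,
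\[
f_\bullet M=Rf_*(M\otimes_{\cD_X}f^*\cD_Y).
\]
We need the following formal properties. Except where indicated, the proofs are those of the classical case; see \cite[Chapter~1]{HTT} and \cite[Sections~2 and~3]{Ko}. They apply to orbifolds because in characteristic $0$ the functor $Rf_*$ on quasi-coherent sheaves has finite cohomological dimension and satisfies the projection formula.

\begin{enumerate}[label=(D\arabic*)]
\item\label{D1} Every module $M$ has a finite Spencer resolution with terms $\cD_X\otimes(\bigwedge^p\cT_X\otimes M)$. For a quasi-coherent $\cO_X$-module $F$,
\[
f_\bullet(\cD_X\otimes F)\cong\cD_Y\otimes Rf_*(F\otimes\omega_X\otimes f^*\omega_Y^\vee).
\]
Consequently $f_\bullet$ preserves $\Dqc$. It preserves coherence if $f$ is proper.
\item\label{D2} Direct images are compatible with composition, with strict \'etale base change, and with base change along a projection $Y\times W\to Y$.
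\item\label{D3} We have $f_\bullet(M\otimes f^*N)\cong f_\bullet M\otimes N$. To see this, apply the identity $(M\otimes_\cO P)\otimes_\cD Q\cong M\otimes_\cD(P\otimes_\cO Q)$ once on $X$ and once on $Y$.
\item\label{D4} If $f$ is log smooth, $f_\bullet$ is relative de Rham cohomology, shifted by the relative dimension. If $f$ is log \'etale, then $\cD_X=f^*\cD_Y$ and $f_\bullet=Rf_*$ is right adjoint to $f^*$.
\item\label{D5} If $i\colon Z\to X$ is a strict closed immersion of codimension $c$, then $i_\bullet\cO_Z\cong R\Gamma_Z\cO_X[c]$.
\end{enumerate}

Let $\tau\colon X\to\ul X$ be the canonical morphism. The functor $\tau^*$ views an ordinary D-module as a logarithmic one. Given coordinates and $\alpha\in k^r$, we write $x^\alpha$ for the rank one connection $(\cO_X,\,d+\sum\alpha_i\,d\log x_i)$.

\section{Quasi-holonomic complexes}\label{sec:qh}

\subsection{Restriction to strata}

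For a stratum $S$ of $X$ and $M\in\Dqc(X)$, let $M|_S=\cO_S\otimes_{\cO_X}M$ be the derived restriction. It is a complex of modules over the ring $\cO_S\otimes\cD_X$. If $S$ is cut out by the coordinates $x_i$ with $i\in I$, this ring is $\cD_{\ul S}[s_i:i\in I]$. The elements $s_i=x_i\partial_{x_i}$ are central and independent of the coordinates; they are the \emph{residues}. The subring $\cD_{\ul S}$ depends on the coordinates, but by the next lemma holonomicity over it does not.

\begin{Lem}\label{lem:stratum}
For a $\cD_{\ul S}[s]$-module $F$ the following are equivalent.
\begin{enumerate}
\item $F$ is coherent and $\dim\Ch(F)\le\dim S$.
\item $F$ is a holonomic $\cD_{\ul S}$-module.
\end{enumerate}
If they hold, each $s_i$ satisfies a polynomial equation on $F$.
\end{Lem}

\begin{proof}
We may take $S$ affine. Under (ii) the last assertion holds because holonomic modules have finite-dimensional endomorphism algebras.

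Suppose that (i) holds and that no polynomial in $s_i$ kills $F$. Then $F\otimes_{k[s_i]}k(s_i)\neq0$. By Bernstein's inequality this module has Gelfand--Kirillov dimension at least $\dim S$ over $k(s_i)$. So $F$ has Gelfand--Kirillov dimension at least $\dim S+1$ over $k$. That dimension equals $\dim\Ch(F)$ by \cite{MS}, a contradiction.

In both cases, then, $F$ is generated over $\cD_{\ul S}$ by an $\cO_S$-coherent subsheaf stable under all $s_i$. The resulting filtration is good over both rings, so the two characteristic varieties have the same dimension.
\end{proof}

\begin{Def}
A complex $M\in\Dqc(X)$ is \emph{quasi-holonomic} if for every stratum $S$ the cohomology modules of $M|_S$ satisfy the conditions of Lemma~\ref{lem:stratum}, \'etale locally. The eigenvalues of the residues on these modules are the \emph{exponents} of $M$. We say that $M$ has \emph{nilpotent residues} if all its exponents are zero.
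\end{Def}

Quasi-holonomic complexes form a thick subcategory $\Dqh(X)$ of $\Dqc(X)$. If the boundary is empty, it is the usual holonomic derived category.

Recall that a coherent $\cD_X$-module $M$ is \emph{holonomic} in the sense of \cite[Definition~3.22]{KT} if $\dim(\Ch(M)\cap T^*X|_S)\le\dim S$ for all strata $S$. We count the zero module as holonomic.

\begin{Lem}\label{lem:KT}
Holonomic modules are quasi-holonomic.
\end{Lem}

\begin{proof}
Near $S$, the complex $M|_S$ is a Koszul complex whose terms are sums of modules $M(-\sum_{i\in J}D_i)$. These have the same characteristic variety as $M$. The cohomology modules are coherent subquotients supported on $S$, so their characteristic varieties lie in $\Ch(M)\cap T^*X|_S$.
\end{proof}

\begin{Rem}
The converse fails even for coherent modules. On the log line, $k[x,x^{-1}]e^{1/x}$ is coherent and has zero fibre at the origin, while its characteristic variety contains the whole cotangent fibre. In particular, the equality in \cite[Lemma~3.17(i)]{KT} is in general only an inclusion.
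\end{Rem}

From now on $\Lambda\subseteq k$ is an additive submonoid, for instance $0$, $\mathbb Q$ or $k$. We write $\Dqh(X)_\Lambda$ for the thick subcategory of complexes with exponents in $\Lambda$.

\begin{Prop}\label{prop:easy}
The categories $\Dqh(-)_\Lambda$ are stable under
\begin{enumerate}
\item inverse images along all morphisms, and tensor products;
\item direct images along strict representable \'etale morphisms;
\item direct images along projections $\ul Z\times Y\to Y$, where $\ul Z$ is a smooth scheme.
\end{enumerate}
\end{Prop}

\begin{proof}
Let $f\colon X\to Y$ send the stratum $S$ to the stratum $T$. Then $(f^*M)|_S$ is the inverse image of $M|_T$. Locally, $M|_T$ is a finite extension of shifts of holonomic $\cD_{\ul T}$-modules $N$ on which the residues act by scalars $\lambda_j\in\Lambda$. Write $f^*y_j=u_j\prod x_i^{a_{ij}}$ near $S$, with $u_j$ units. As a $\cD_{\ul S}$-complex, the inverse image of $N$ is the ordinary one twisted by the connection $d+\sum\lambda_j\,d\log u_j$. It is therefore holonomic, and $s_i$ acts on it by $\sum_j a_{ij}\lambda_j$. Restriction to strata also commutes with tensor products, under which residues add. This proves (i).

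In (ii) and (iii), the direct image is computed by a relative de Rham complex which is linear over the functions on the target. Its formation commutes with restriction to strata. On a stratum it is the ordinary direct image, with the residues acting by functoriality. Bernstein's theorem now applies.
\end{proof}

In particular $\tau^*N$ is quasi-holonomic with nilpotent residues for every ordinary holonomic complex $N$. For a closed subset $Z$, the functor $R\Gamma_Z=-\otimes R\Gamma_Z\cO_X$ therefore preserves $\Dqh(X)_\Lambda$.

\subsection{Generators}

\begin{Prop}\label{prop:gen}
Let $X$ be an affine log variety with coordinates. Then $\Dqh(X)_\Lambda$ is generated, as a triangulated category, by the objects $\tau^*N\otimes x^\alpha$, where $N$ is a holonomic $\cD_{\ul X}$-module and $\alpha\in\Lambda^r$.
\end{Prop}

\begin{proof}
For $I\subseteq\{1,\dots,r\}$, let $j_I\colon X_I\to X$ be the open set where $x_i\ne0$ for $i\notin I$. Put $S_I=\{x_i=0\text{ for }i\in I\}\subseteq X_I$. The triangles $R\Gamma_{\{x_i=0\}}M\to M\to M[x_i^{-1}]$ exhibit any $M$ as a finite extension of the objects $j_{I\bullet}R\Gamma_{S_I}j_I^*M$. The functor $j_{I\bullet}$ sends the proposed generators to such generators, with $\alpha_i=0$ for $i\notin I$. We may therefore assume that $M$ is a bounded complex of modules supported on $S=\{x_1=\dots=x_r=0\}$. The coordinates identify these with modules over $\cD_{\ul S}\otimes k\langle x,s\rangle$ on which the $x_i$ are locally nilpotent.

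Let $A\subseteq\Lambda^r$ be the finite set of joint eigenvalues of $s=(s_1,\dots,s_r)$ on the cohomology of $M|_S$. Put $\mathbf 1=(1,\dots,1)$. The complex $M$ is the colimit of the complexes $\RHom_{\cO}(\cO/(x)^m,M)$. The successive cones are sums of copies of $M|_S[-r]$, indexed by monomials $x^\nu$, on which $s$ is shifted by $-\mathbf 1-\nu$. Hence $s$ acts locally finitely on the cohomology of $M$, with eigenvalues in
\begin{equation}\label{eq:weights}
A-\mathbf 1-\bN^r.
\end{equation}
In particular $M=0$ if $A$ is empty. We use induction on the size of $A$.

Choose $\alpha\in A$ maximal for the order defined by $\bN^r$, and put $\lambda=\alpha-\mathbf 1$. Write $M_\mu$ for the localization of the $k[s]$-complex $M$ at $s=\mu$. By \eqref{eq:weights}, $M_{\lambda+\nu}$ is acyclic for $0\ne\nu\in\bN^r$. The summand $(M|_S)_\alpha$ of $M|_S$ is the Koszul complex with terms $M_{\lambda+\nu}$, $\nu\in\{0,1\}^r$. So projection to the first term is an isomorphism
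\begin{equation}\label{eq:top}
(M|_S)_\alpha\cong M_\lambda[r]
\end{equation}
of $\cD_{\ul S}$-complexes. In particular $M_\lambda$ has holonomic cohomology.

For a $\cD_{\ul S}[s]$-module $N$ put $C(N)=\bigoplus_{\nu\in\bN^r}Nx^{-\nu}$. Here $x_i$ acts by multiplication and kills the terms with $\nu_i=0$, while $s_i(nx^{-\nu})=((s_i-\nu_i)n)x^{-\nu}$. The functor $C$ is exact and $C(N)|_S\cong N[r]$, with $s$ shifted by $\mathbf 1$. If $\phi\colon M\to M_\lambda$ is the localization map, then
\[
M\longrightarrow C(M_\lambda),\qquad m\longmapsto\sum_\nu\phi(x^\nu m)\,x^{-\nu},
\]
is a morphism of complexes of $\cD_X$-modules. By \eqref{eq:top}, its restriction to $S$ is the projection onto $(M|_S)_\alpha$. So the induction hypothesis applies to its cone.

Finally, $C(M_\lambda)$ is a finite extension of shifts of modules $C(N)$ with $N$ holonomic and $s=\lambda$ on $N$. Such a module is $\tau^*N'\otimes x^\alpha$, where $N'$ is the ordinary direct image of $N$ along $\ul S\to\ul X$.
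\end{proof}

\begin{Cor}\label{cor:gen}
For a log orbifold $X$, the thick subcategory $\Dqh(X)_\Lambda$ is generated by the objects $q_\bullet(\tau^*N\otimes x^\alpha)$. Here $q\colon U\to X$ is strict and \'etale, $U$ is affine with coordinates, and $N,\alpha$ are as above. One may take the $U$ from any affine open cover of the charts $V$, with any choice of coordinates.
\end{Cor}

\begin{proof}
By Mayer--Vietoris and Proposition~\ref{prop:easy}, every object is a finite extension of direct images of such objects on the members of a given open cover. A complex on $[V/G]$ is a summand of the direct image of its pullback to $V$. Now use Proposition~\ref{prop:gen}.
\end{proof}

\begin{Cor}\label{cor:minimal}
Suppose that thick subcategories $\mathbf C(X)\subseteq\Dqc(X)$ are given for all log varieties. Assume that they contain the vector bundles with integrable logarithmic connection, and are stable under inverse images, tensor products and strict direct images. Then $\Dqh(X)\subseteq\mathbf C(X)$.
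\end{Cor}

\begin{proof}
Ordinary holonomic complexes are generated by direct images of connections on smooth locally closed subvarieties, so they lie in $\mathbf C(\ul U)$. Apply Corollary~\ref{cor:gen}.
\end{proof}

\section{Direct images along exact morphisms}\label{sec:exact}

\begin{Thm}\label{thm:exact}
Let $f\colon X\to Y$ be a morphism of log orbifolds.
\begin{enumerate}
\item If $f$ is exact, then $f_\bullet\Dqh(X)\subseteq\Dqh(Y)$.
\item If $f$ is saturated, then $f_\bullet\Dqh(X)_\Lambda\subseteq\Dqh(Y)_\Lambda$.
\item If $X$ and $Y$ are log varieties and $f$ is not exact, there is a holonomic $\cD_X$-module whose direct image is not quasi-holonomic.
\end{enumerate}
\end{Thm}

The idea is to separate the change of log structure from the ordinary direct image. For a morphism of log varieties we use the factorization
\[
X\xrightarrow{\ \gamma=(\tau,f)\ }Z=\ul X\times Y\xrightarrow{\ p\ }Y.
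\]
The map $\gamma$ is a closed immersion of the underlying schemes, but it is usually not strict. The next two lemmas describe its effect on a connection. Put $n=\dim X$ and $m=\dim Y$.

\begin{Lem}\label{lem:graph}
If $f$ is exact and $E$ is a vector bundle with integrable logarithmic connection on $X$, then $\gamma_\bullet E$ has holonomic cohomology.
\end{Lem}

\begin{proof}
As a complex of right modules, $\gamma_\bullet E$ is the de Rham complex of $E\otimes\gamma^*\cD_Z$, placed in degrees $-n,\dots,0$. Its terms are coherent over $\cD_Z$. Filter it by order. The associated graded complex lives on $X\times_ZT^*Z$. Up to a vector bundle, it is the Koszul complex of the $n$ components of
\[
d\gamma^t\colon X\times_ZT^*Z\longrightarrow T^*X .
\]
So the characteristic varieties of the cohomology modules lie in $K=\ker d\gamma^t$.

Let $S$ be a stratum of $X$ of codimension $a$, mapping into a stratum $T$ of $Y$ of codimension $b$. At a point of $S$, the image of $\Omega_{\ul X}\to\Omega_X$ is the kernel of the residue map to $k^a$, and so has dimension $n-a$. The composite of $f^*\Omega_Y\to\Omega_X$ with the residue map has the rank of the $a\times b$ matrix $(a_{ij})$. The columns of this matrix are non-zero, and by exactness they have disjoint supports. Its rank is therefore $b$. Thus $d\gamma^t$ has rank $n-a+b$ along $S$, and
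\begin{equation}\label{eq:dim}
\dim K|_S=(n-a)+(n+m)-(n-a+b)=n+m-b .
\end{equation}
This is the dimension of $\ul X\times T$.
\end{proof}

\begin{Lem}\label{lem:exponents}
Suppose that $X$ and $Y$ have coordinates satisfying \eqref{eq:sat}. Then every exponent of $\gamma_\bullet(x^\alpha)$ is one of the $\alpha_i$.
\end{Lem}

\begin{proof}
Let $T$ be a stratum of $Y$. After shrinking and renumbering, $T=\{y_1=\dots=y_b=0\}$. The restriction of $\gamma_\bullet(x^\alpha)$ to $\ul X\times T$ is computed by a filtered complex. Its associated graded is the Koszul complex of $y_1,\dots,y_b$ and the components of $d\gamma^t$. These are $n+b$ functions on a smooth scheme of dimension $2n+m$, and by \eqref{eq:dim} they form a regular sequence. So the restriction is concentrated in degree $0$. As a right module it is generated by the image of the generator $u$ of $H^0\gamma_\bullet(x^\alpha)$.

Consider the vector fields $\delta_i=\partial_{x_i}+\sum_l\partial_{x_i}(f^*w_l)\,\partial_{w_l}$ on $Z$. They commute with each other, with $y_j$ and $s_j=y_j\partial_{y_j}$, and with $x_{i'}$ for $i'\neq i$. For $i\in I_j$ we have $d\gamma(x_i\partial_{x_i})=x_i\delta_i+s_j$. Hence
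\[
u\,(x_i\delta_i+s_j+\alpha_i)=0\quad(i\in I_j),\qquad u\,y_j=u\prod_{i\in I_j}x_i .
\]
It follows that
\[
u\prod_{i\in I_j}(s_j+\alpha_i)=\pm\, u\prod_{i\in I_j}x_i\delta_i=\pm\, u\Bigl(\prod_{i\in I_j}\delta_i\Bigr)y_j .
\]
Since $s_j$ is central modulo $y_j$, the restriction is killed by $\prod_{i\in I_j}(s_j+\alpha_i)$. Passing to left modules changes the sign of $s_j$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:exact}]
Statements (i) and (ii) are \'etale local on $Y$, so we may assume that $Y$ is an affine scheme. By Corollary~\ref{cor:gen}, \ref{D2} and Proposition~\ref{prop:easy}(ii), we may further assume that $X$ and $Y$ are log varieties with coordinates and that $M=\tau^*N\otimes x^\alpha$. In case (ii) we may also assume \eqref{eq:sat} and $\alpha\in\Lambda^r$. Let $p_1\colon Z\to\ul X$ be the first projection. By \ref{D3},
\[
f_\bullet M\cong p_\bullet\gamma_\bullet(\gamma^*p_1^*N\otimes x^\alpha)\cong p_\bullet\bigl(p_1^*N\otimes\gamma_\bullet(x^\alpha)\bigr).
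\]
Both statements now follow from Lemmas~\ref{lem:KT}, \ref{lem:graph} and~\ref{lem:exponents} and Proposition~\ref{prop:easy}.

For (iii) we use right modules. Choose $i$ such that $a_{ij}\ne0$ for $b\ge2$ indices $j$. Let $v\in D_i$ be a closed point on no other component, so that $f(v)$ lies on a stratum $T$ of codimension $b$. Left multiplication by $x_i\partial_{x_i}$ is an injective endomorphism of $k(v)\otimes_{\cO}\cD_X$. Its cokernel $M$ has a characteristic variety of dimension $n-1$, so it is holonomic.

The direct image of this endomorphism is multiplication by $\sum_ja_{ij}s_j$ on $k(f(v))\otimes_\cO\cD_Y=k[s_1,\dots,s_b,\partial_w]$. Hence
\[
f_\bullet M\cong k[s_1,\dots,s_b,\partial_w]\big/\bigl(\textstyle\sum_ja_{ij}s_j\bigr).
\]
This module is killed by all $y_j$, so it equals $H^0$ of its restriction to $T$. As $b\ge2$, the residues satisfy no polynomial equation on it.
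\end{proof}

\begin{Cor}\label{cor:ext}
For $M,M'\in\Dqh(X)$, the de Rham cohomology of $M$ and the total cohomology of $\RHom_{\cD_X}(M,M')$ are finite-dimensional.
\end{Cor}

\begin{proof}
The morphism to a point is exact, which gives the first claim. For the second, Corollary~\ref{cor:gen} and \ref{D4} reduce us to the case where $X$ has coordinates and $M'=\tau^*N\otimes x^\alpha$. After twisting $M$ we may assume $\alpha=0$. Then
\[
\RHom_{\cD_X}(M,\tau^*N)\cong\RHom_{\cD_{\ul X}}(\cD_{\ul X}\otimes_{\cD_X}M,\,N).
\]
Since $\omega_X=\omega_{\ul X}(\partial X)$, we have $\cD_{\ul X}\otimes_{\cD_X}M\cong\tau_\bullet(M(-\partial X))$. This complex is holonomic by Theorem~\ref{thm:exact}, so the classical finiteness theorem applies.
\end{proof}

\section{The abelian category}\label{sec:abelian}

A condition on derived fibres has no formal reason to be compatible with truncation. Indeed, cofinite modules over a commutative ring do not form an abelian category in general \cite{Ha}. In our setting the residues and Theorem~\ref{thm:exact} give enough control.

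\begin{Thm}\label{thm:abelian}
A complex in $\Dqc(X)$ is quasi-holonomic if and only if its cohomology modules are. Thus quasi-holonomic modules are closed under kernels, cokernels and extensions.
\end{Thm}

\begin{proof}
The second assertion follows from the first by taking cones, and the ``if'' part of the first is clear. So let $M\in\Dqh(X)$. The question is \'etale local. We assume that $X$ is affine with coordinates and use induction on $r$, the case $r=0$ being classical.

Put $x=x_r$, $s=x\partial_x$ and $H=\{x=0\}$. Give $H$ the boundary $\{x_1\cdots x_{r-1}=0\}$. The theorem holds on $H$ and on $X\setminus H$ by induction. Form $X\times_{\bA^{n-1}}H$ using the coordinates other than $x$. Over $x=0$ it is the disjoint union of the diagonal copy of $H$ and a closed subset. Invert a function equal to $1$ on the former and $0$ on the latter. This gives an affine \'etale neighbourhood of $H$, by which we replace $X$. We now have a retraction $p\colon X\to H$ compatible with the coordinates. Every $\cD_X$-module becomes a $\cD_H$-module, and this action commutes with $x$ and $s$.

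Let $L=M[x^{-1}]$ and $R=R\Gamma_HM$. The modules $H^i(L)$ are quasi-holonomic, by induction and because $X\setminus H\to X$ is affine.

Call an $x$-power torsion $\cD_X$-module $F$ \emph{admissible} if it has the following two properties.
\begin{enumerate}[label=(\alph*)]
\item We have $F=\bigoplus_{\lambda\in k}F_\lambda$, where $F_\lambda$ is a quasi-holonomic $\cD_H$-module killed by a power of $s-\lambda$.
\item The map $x\colon F_{\lambda-1}\to F_\lambda$ is bijective for all but finitely many $\lambda$.
\end{enumerate}
An admissible module is quasi-holonomic, since $\cO_H\otimes F$ is a finite sum of cones of maps between quasi-holonomic $\cD_H$-modules.

We claim that each $H^i(R)$ is admissible. The complex $K=\cO_H\otimes R$ is quasi-holonomic on $H$. By Corollary~\ref{cor:ext}, some polynomial in $s$ kills its cohomology. Hence $s$ is locally finite on the kernel of each power of $x$ in $H^i(R)$, and so on $H^i(R)$ itself. Localizing over $k[s]$ gives triangles of $\cD_H$-complexes
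\[
R_{\lambda-1}\xrightarrow{\ x\ }R_\lambda\longrightarrow K_\lambda .
\]
Here $K_\lambda$ is a summand of $K$ and vanishes for almost all $\lambda$. This gives (b). As $x$ is locally nilpotent on cohomology, it also gives $R_{\lambda+l}=0$ for large integers $l$. So $R_\lambda$ is a finite extension of shifts of the $K_{\lambda+l}$. It is therefore quasi-holonomic on $H$, and its cohomology is killed by a power of $s-\lambda$. The induction hypothesis now gives (a).

Next let $J$ be the image of the connecting map $H^i(L)\to H^{i+1}(R)$. We claim that $J$ is admissible as well. For large $l$, the generalized eigenspace $J_\lambda$ is the image of
\begin{equation}\label{eq:image}
H^i(L)/(s-\lambda)^lH^i(L)\longrightarrow H^{i+1}(R)_\lambda .
\end{equation}
By \ref{D4}, the cone of $s-\lambda$ on $H^i(L)$ is $p_\bullet(H^i(L)\otimes x^{-\lambda})$. The morphism $p$ is exact, so this cone is quasi-holonomic by Theorem~\ref{thm:exact}. The same then holds for the cone of $(s-\lambda)^l$. By induction, the source of \eqref{eq:image} is a quasi-holonomic $\cD_H$-module, and so is the image $J_\lambda$.

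Multiplication by $x$ is surjective on $J$, because it is bijective on $H^i(L)$. It is injective on almost all $J_\lambda$, because $J\subseteq H^{i+1}(R)$. Thus $J$ is admissible.

The kernels and cokernels of the connecting maps are now quasi-holonomic, since each lies in a short exact sequence with two quasi-holonomic modules. Each $H^i(M)$ is an extension of such a kernel by such a cokernel.
\end{proof}

\begin{Rem}\label{rem:noduality}
Let $X$ be the log line and $j\colon U\to X$ the complement of the origin. Then $j^*\colon\Dqh(X)\to\Dqh(U)$ has no left adjoint.

Indeed, its value $L$ on $\cO_U$ would satisfy $j^*L\cong\cO_U$, and $\RHom(L,F)=0$ for every quasi-holonomic $F$ supported at $0$. Taking for $F$ the skyscrapers $k[s]/(s-\lambda)$ gives $L|_0=0$, hence $L\cong k[x,x^{-1}]$. But this module maps onto $k[x,x^{-1}]/k[x]$. Since $j^*$ does have the right adjoint $j_\bullet$, no anti-autoequivalence of $\Dqh(X)$ restricts to the usual duality on $U$.
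\end{Rem}

\section{Arbitrary morphisms}\label{sec:all}

We first show that the exactness hypothesis cannot be removed by choosing a different class of modules.

\begin{Ex}\label{ex:infinite}
On the log plane, $k[x,y/x]$ and $k[x/y,y]$ are the direct images of $\cO$ from the two charts of the blow-up of the origin. With $u=y/x$ and $v=x/y$, their derived tensor product is $k[x,u,v]/(x(1-uv))$. Its space of horizontal sections is the infinite-dimensional space $k[uv]$.
\end{Ex}

We therefore change the functor. If $\pi$ is a morphism between modifications, then $\pi_\bullet\pi^*\cong\mathrm{id}$ by \ref{D4} and $R\pi_*\cO=\cO$. So $\pi^*$ is fully faithful.

\begin{Def}
For a log variety $X$ we set
\[
\Dqh(X_\infty)_\Lambda=\varinjlim_{X'}\Dqh(X')_\Lambda ,
\]
where $X'$ runs over the modifications of $X$ and the transition functors are the inverse images. We omit $\Lambda$ when $\Lambda=k$.
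\end{Def}

The category $\Dqh(X_\infty)$ contains $\Dqh(X)$ as a full subcategory, and its Ext groups are finite-dimensional. By Proposition~\ref{prop:easy}, inverse images and tensor products pass to the limit.

Let $f\colon X\to Y$ be a morphism of log varieties, $X_1$ a modification of $X$, and $M\in\Dqc(X_1)$. For a modification $Y'$ of $Y$, choose a finer modification $\rho\colon X'\to X_1$ such that $f$ lifts to $f'\colon X'\to Y'$. Put
\[
P_{Y'}(M)=f'_\bullet\rho^*M .
\]
By \ref{D2} and the full faithfulness just noted, this does not depend on $X'$. For the same reasons, $\pi_\bullet P_{Y''}(M)\cong P_{Y'}(M)$ for every finer modification $\pi\colon Y''\to Y'$. Adjunction gives natural maps $\pi^*P_{Y'}(M)\to P_{Y''}(M)$.

\begin{Thm}\label{thm:stable}
There is a modification $Y_0$ of $Y$, depending only on $f$ and $X_1$, with the following properties.
\begin{enumerate}
\item If $M\in\Dqh(X_1)_\Lambda$, then $P_{Y_0}(M)\in\Dqh(Y_0)_\Lambda$.
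\item For every finer modification $\pi\colon Y'\to Y_0$ and every $M\in\Dqc(X_1)$, the map $\pi^*P_{Y_0}(M)\to P_{Y'}(M)$ is an isomorphism.
\end{enumerate}
\end{Thm}

\begin{proof}
Take a saturated lift $f_0\colon X_0\to Y_0$ as in Lemma~\ref{lem:AK}, and replace $M$ by its pullback to $X_0$. Then (i) is Theorem~\ref{thm:exact}(ii).

The map in (ii) is the counit $\pi^*\pi_\bullet P_{Y'}(M)\to P_{Y'}(M)$. It is an isomorphism as soon as $P_{Y'}(M)$ lies in the essential image of the fully faithful functor $\pi^*$. By \ref{D1} it suffices to check this for $M=\cD_{X_0}\otimes F$ with $F$ quasi-coherent.

Put $G=F\otimes\omega_{X_0}\otimes f_0^*\omega_{Y_0}^\vee$. Modifications are log \'etale, so they are compatible with $\cD$ and $\omega$. By \ref{D1} and Lemma~\ref{lem:Obc},
\[
P_{Y'}(M)\cong\cD_{Y'}\otimes Rf'_*\rho^*G\cong\cD_{Y'}\otimes\pi^*Rf_{0*}G\cong\pi^*(\cD_{Y_0}\otimes Rf_{0*}G).\qedhere
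\]
\end{proof}

\begin{Def}
The \emph{stable direct image} $f_+\colon\Dqh(X_\infty)\to\Dqh(Y_\infty)$ sends $M$ to $P_{Y'}(M)$, for any sufficiently fine $Y'$.
\end{Def}

By the proof of the theorem, $f_+$ is computed by the direct image along any saturated lift of $f$ on whose source $M$ is defined. In particular it extends the functor of \cite{KT} for strict morphisms, and for the morphism to a point it is logarithmic de Rham cohomology.

A fibre product of log varieties is in general singular. As in the classical theory, we treat modules on it as modules on a smooth ambient space with prescribed support.

\begin{Thm}\label{thm:formalism}
Let $f\colon X\to Y$ be any morphism of log varieties, and let $M\in\Dqh(X_\infty)$ and $N\in\Dqh(Y_\infty)$.
\begin{enumerate}
\item If the exponents of $M$ lie in $\Lambda$, then so do those of $f_+M$. In particular $f_+$ preserves nilpotence of residues.
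\item If $f$ is proper and $M$ is coherent, then $f_+M$ is coherent.
\item For $g\colon Y\to W$ we have $(gf)_+\cong g_+f_+$.
\item We have $f_+(M\otimes f^*N)\cong f_+M\otimes N$.
\item Let $g\colon W\to Y$ be any morphism, and let $p,q$ be the projections from $X\times W$ to $X$ and $W$. On a sufficiently fine modification of $X\times W$, the pullback of the fine saturated fibre product $X\times_YW$ is a strict closed substack $Z$, and
\[
g^*f_+M\cong q_+R\Gamma_Z\,p^*M\,[\dim Y].
\]
\end{enumerate}
\end{Thm}

\begin{proof}
Statement (i) is Theorem~\ref{thm:stable}(i). By part (ii) of that theorem, any finite number of stable direct images can be computed on common, sufficiently fine modifications. So (ii), (iii) and (iv) follow from \ref{D1}, \ref{D2} and \ref{D3}.

For (v), write $p_Y$ and $p_W$ for the projections from $Y\times W$. If $f_0$ is a saturated lift of $f$, then $f_0\times\mathrm{id}_W$ is saturated too. So \ref{D2} gives $p_Y^*f_+M\cong(f\times\mathrm{id})_+p^*M$. Let $e=(g,\mathrm{id})\colon W\to Y\times W$ be the graph of $g$. Using (iii) and (iv) we obtain
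\begin{align*}
g^*f_+M&\cong p_{W+}e_+e^*p_Y^*f_+M\\
&\cong p_{W+}\bigl(e_+\cO\otimes(f\times\mathrm{id})_+p^*M\bigr)
\cong q_+\bigl((f\times\mathrm{id})^*e_+\cO\otimes p^*M\bigr).
\end{align*}

It remains to compute $e_+\cO$. The map $e$ embeds $\Sigma_W$ as a graph in $\Sigma_Y\times\Sigma_W$, compatibly with the lattices. Choose a stacky subdivision of the product in which the graph of each cone is a union of cones. Give $\Sigma_W$ the induced stacky subdivision. The resulting morphism $e'\colon W'\to(Y\times W)'$ is strict and proper. It is the fine saturated base change of the monomorphism $e$, so it is a monomorphism. Hence it is a closed immersion.

Strict morphisms are saturated, so \ref{D5} gives $e_+\cO\cong R\Gamma_{W'}\cO[\dim Y]$. Now choose a modification of $X\times W$ which maps to $(Y\times W)'$. The preimage of $W'$ in it is $Z$. Local cohomology of $\cO$ commutes with derived inverse images, so $(f\times\mathrm{id})^*e_+\cO\cong R\Gamma_Z\cO[\dim Y]$.
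\end{proof}

When all boundaries are empty there are no non-trivial modifications, and Theorems~\ref{thm:stable} and~\ref{thm:formalism} reduce to Bernstein's theorem with its usual compatibilities.

\begin{thebibliography}{KKMS}

\bibitem[AK]{AK} D.~Abramovich and K.~Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. 139 (2000).

\bibitem[BCS]{BCS} L.~Borisov, L.~Chen and G.~Smith, \emph{The orbifold Chow ring of toric Deligne--Mumford stacks}, J. Amer. Math. Soc. 18 (2005).

\bibitem[Ha]{Ha} R.~Hartshorne, \emph{Affine duality and cofiniteness}, Invent. Math. 9 (1970).

\bibitem[HTT]{HTT} R.~Hotta, K.~Takeuchi and T.~Tanisaki, \emph{D-modules, perverse sheaves, and representation theory}, Progress in Mathematics 236, Birkh\"auser, 2008.

\bibitem[IKN]{IKN} L.~Illusie, K.~Kato and C.~Nakayama, \emph{Quasi-unipotent logarithmic Riemann--Hilbert correspondences}, J. Math. Sci. Univ. Tokyo 12 (2005).

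\bibitem[KKMS]{KKMS} G.~Kempf, F.~Knudsen, D.~Mumford and B.~Saint-Donat, \emph{Toroidal embeddings I}, Lecture Notes in Mathematics 339, Springer, 1973.

\bibitem[Ko]{Ko} C.~Koppensteiner, \emph{The de Rham functor for logarithmic D-modules}, Selecta Math. 26 (2020), arXiv:1904.07918.

\bibitem[KT]{KT} C.~Koppensteiner and M.~Talpo, \emph{Holonomic and perverse logarithmic D-modules}, Adv. Math. 346 (2019), arXiv:1802.00732.

\bibitem[MS]{MS} J.~C.~McConnell and J.~T.~Stafford, \emph{Gelfand--Kirillov dimension and associated graded modules}, J. Algebra 125 (1989).

\bibitem[Mo]{Mo} S.~Molcho, \emph{Universal stacky semistable reduction}, Israel J. Math. 242 (2021).

\bibitem[Sa]{Sa} C.~Sabbah, \emph{Morphismes analytiques stratifi\'es sans \'eclatement et cycles \'evanescents}, Ast\'erisque 101--102 (1983).

\bibitem[SST]{SST} S.~Scherotzke, N.~Sibilla and M.~Talpo, \emph{On a logarithmic version of the derived McKay correspondence}, Compos. Math. 154 (2018).

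\bibitem[TV]{TV} M.~Talpo and A.~Vistoli, \emph{Infinite root stacks and quasi-coherent sheaves on logarithmic schemes}, Proc. London Math. Soc. 116 (2018).

\end{thebibliography}

\end{document}
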